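\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\cal H}}
\newcommand{\MM}{{\cal M}}
\newcommand{\LL}{{\cal L}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\QED}{\hspace*{\fill}Q.E.D.\vskip2mm}
\begin{document}
\title{\bf Bulk and Boundary in Conformal QFT\\ without Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Longo--Rehren correspondence between non-local chiral extensions, boundary CFTs and two-dimensional CFTs is extended to an arbitrary conformal net, with no assumption on its sectors or on the index. The induced local algebras are generated by intertwiners of $\alpha$-induced endomorphisms. Every split extension determines a unique theory on the cylinder. This theory has positive energy and integer spin, is Haag dual for any number of double-cones, and determines the extension up to Morita equivalence. Conversely, every split two-dimensional conformal net with equal central charges admits a boundary with a unique vacuum.
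\end{abstract}

\section{Introduction}

A conformal field theory on the half-plane $x>0$, whose boundary reflects left-moving into right-moving observables, contains a single chiral net $A$. The chiral observables of a double-cone $O=\{t+x\in I,\ t-x\in J\}$ are $A(I)\vee A(J)$. Longo and Rehren \cite{LR04} discovered that the other local fields come from an extension $B$ of $A$ which lives on the boundary and is in general non-local. The largest possible local algebras are
\begin{equation}
B_+(O)=B(K)'\cap B(L), \tag{1.1}
\end{equation}
where $K$ is the interval between $J$ and $I$, and $L$ is the smallest interval containing both. Their main theorem \cite[Thm.~4.1]{LR04} identifies $A(I)\vee A(J)\subset B_+(O)$ with the local inclusion of a theory without boundary, the $\alpha$-induction construction $B_2^\alpha$ of \cite{R}. It assumes that $A$ is completely rational, so that $B$ has finite index, and it is proved by comparing two Q-systems.

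The simplest model already lies outside this setting. If $A=B$ is generated by a $U(1)$ current $j$, then (1.1) contains the Weyl operators $e^{ij(f)}$ with $f$ supported in $L$ and constant on $K$ \cite{LR09}. The constant is any real number, so the charges form a continuum. The theory without boundary should be the non-compact boson, which has no vacuum vector and is not given by a Q-system.

In this article we drop both rationality and finiteness of the index. Their role is taken over by the split property, which allows one to cut a strip in the middle and to join the pieces in a different order. The results hold for every conformal net $A$; the definitions are collected in Sect.~2.

In Sect.~3 we compute (1.1) for an arbitrary extension $B$: it is generated by the self-intertwiners of products $\alpha^-_\sigma\alpha^+_\tau$ of $\alpha$-induced endomorphisms (Thm.~3.1). The sectors $\sigma,\tau$ need not have conjugates.

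Sect.~4 contains the main result (Thm.~4.1). If $B$ is split, there is exactly one net $B_2\supset A\otimes A$ on the cylinder which is locally isomorphic to $B_+$. It has positive energy and integer spin, and it satisfies Haag duality for any finite number of double-cones. Neither $B$ nor $B_2$ needs to have a vacuum.

In Sect.~5 we prove that two split extensions have the same net $B_2$ if and only if they are Morita equivalent (Thm.~5.1).

In Sect.~6 we go in the opposite direction. Every split net $B_2\supset A\otimes A$ with a vacuum is locally isomorphic to a boundary CFT with a unique vacuum, which is of the form (1.1) if $B_2$ has the above duality property (Thm.~6.1). Taking for $A$ a Virasoro net gives a conformal boundary for every split theory with equal central charges.

For completely rational $A$, the correspondence was developed further in \cite{LR09}, boundaries were added in \cite{CKL}, and the Morita classification was obtained in \cite{BKL} from the theorem of Kong and Runkel \cite{KR}. Discrete extensions of infinite index are studied in \cite{DG,X}. The closest earlier work is that of Gui \cite{G26}, who constructs the bulk theory and proves its duality properties for arbitrary $A$ in the Cardy case $B=A$, by Connes fusion. We take from him the use of the strip with two boundaries and the formulation of Morita equivalence by commutants. He proposes the non-Cardy case, and the equivalence proved in Thm.~5.1, as open directions \cite[Sect.~1.5]{G26}. He also leaves integer spin open for his construction \cite[Problem~1.4]{G26}; we prove it for ours, the Cardy case included.

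Several of the tools have a history. The split isomorphism was used to pass between the half-plane and the plane in \cite{LR09,CKL}, and to build sectors in \cite{LX}. Gluing of representations is taken from \cite{BDH}, and the uniqueness argument of Sect.~4.3 from \cite{KLM}. A tensor product structure of the time-zero net in rational diagonal theories appears in \cite{JST}.

In one respect we assume more than \cite{LR04}: the net $A$ is covariant under diffeomorphisms, and not only under the M\"obius group.

\section{Boundary and bulk nets}

{\bf 2.1. Geometric preliminaries.}

(i) An {\em interval} is an open interval $I=(a,b)\subset\RR$ of length less than $2\pi$. We put $I'=(b,a+2\pi)$ and write $I\Subset\tilde I$ if $\bar I\subset\tilde I$. As arguments of $A$, intervals are read in $S^1=\RR/2\pi\ZZ$. A statement about {\em short} intervals is meant for all intervals below some length, which may depend on the data at hand.

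(ii) $G$ is the group of diffeomorphisms of $\RR$ commuting with the translation by $2\pi$. An element is {\em supported in} $E$ if it fixes all points outside $E+2\pi\ZZ$. We put $\bar g(y)=-g(-y)$.

(iii) A double-cone is a set $O=I\times J$ in the coordinates $(t+x,t-x)$, on which $G\times G$ acts. The cylinder is the quotient of the plane by the translation $z:x\mapsto x+2\pi$, and the causal complement of $O$ in it is $O'=I'\times(J'-2\pi)$. The double-cone with base $(a,b)$ at time zero is $O(a,b)=(a,b)\times(-b,-a)$. For any net $N$ we abbreviate $N(O(a,b))$ by $N(a,b)$. A diffeomorphism $g$ of space acts as $(g,\bar g)$.

(iv) A double-cone lies {\em within the strip} if its closure is contained in $0<x<\pi$. It then determines intervals $K\Subset L$ as in (1.1), written $K_O,L_O$ when necessary. The diagonal action of $G$ on these double-cones is transitive. The half-plane is conformally the part $|t\pm x|<\pi$ of the strip.

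\vskip2mm
{\bf 2.2. The chiral net.}

Hilbert spaces are separable, homomorphisms are unital, and tensor products are spatial. An inclusion of factors $P\subset Q$ on $H$ is {\em split} if there is an intermediate type I factor. Then $P\vee Q'\cong P\otimes Q'$ naturally. Two faithful normal representations with properly infinite commutants are unitarily equivalent \cite{T}. So if $P'\cap Q$ contains a type III factor, as it always will, there is a unitary $W:H\to H\otimes H$ with
\[ W\,pq\,W^*=p\otimes q\qquad(p\in P,\ q\in Q'). \]
We call $W$ a {\em split unitary} for the pair $(P,Q')$.

Let $A$ be a non-trivial, irreducible, local, diffeomorphism covariant net on $S^1$, with vacuum $\Omega_0\in H_0$. A {\em representation} of $A$ is a compatible family of normal representations of the algebras $A(I)$ on one Hilbert space. We use the following known facts.

(A1) The $A(I)$ are type III factors with cyclic vector $\Omega_0$, and $A(I)'=A(I')$. The net is additive: $A(I)$ is generated by the algebras of any open cover of $I$ by subintervals \cite{GL,FJ}.

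(A2) $A(I)\subset A(\tilde I)$ is split for $I\Subset\tilde I$ \cite{MTW}.

(A3) Let $\tilde G$ be the group of pairs $(g,Y)$, where $g\in G$ and $Y$ is a unitary representing $g$ on $H_0$. If $g$ is supported in $I$, then $Y\in A(I)$, and such local pairs generate $\tilde G$. Every representation $\pi$ of $A$ has a unique continuous unitary representation $U_\pi$ of $\tilde G$ with $U_\pi(g,Y)=\pi(Y)$ for local pairs, and $U_\pi$ implements the covariance of $\pi$ \cite{H,G21}. The covering of the M\"obius group embeds in $\tilde G$ through the vacuum representation, and the generator of rotations in $U_\pi$ is positive \cite{W}. We write $U_\pi(g)$ and $U_0(g)$ when the phase is irrelevant.

(A4) The PCT conjugation $\Theta$ satisfies $\Theta A(I)\Theta=A(-I)$ and $\Theta e^{isL_0}\Theta=e^{-isL_0}$ \cite{GL}. If $Y$ represents $g$, then $\Theta Y\Theta$ represents $\bar g$, because the diffeomorphism covariance of $A$ is unique \cite{CKLW}.

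Two elementary lemmas on extending local data, used throughout, are proved in App.~A.

\vskip2mm
{\bf 2.3. Extensions and their induced nets.}

{\bf 2.1 Definition:} A {\em chiral extension} of $A$ is a representation $\pi$ of $A$ on a Hilbert space $H$, together with an isotonous family of von Neumann algebras $B(I)$ on $H$ such that
\[ \pi(A(I))\subset B(I)\subset\pi(A(I'))',\qquad \Ad U_\pi(g)\,(B(I))=B(gI)\quad(g\in G). \]
It is {\em split} if the $B(I)$ are factors and $B(K)\subset B(L)$ is split for $K\Subset L$.

{\it Remarks:} 1. The finite index extensions of \cite{LR04} are examples. They are $G$-covariant, since $B(I)$ is generated by $\pi(A(I))$ and a canonical isometry which $U_\pi(g)$ transports to one for $gI$. They are split by (A2) and \cite[Prop.~3.6]{LR04}, whether or not $A$ is rational. A split extension of a conformal net is also a split extension of its Virasoro subnet, usually of infinite index.

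2. The commutants $B^c(I'):=B(I)'$ form another chiral extension. One may think of $B$ and $B^c$ as living on the left and the right edge of the strip.

3. There are $g_k\to\id$ in $G$ with $g_kI\Subset I$. Hence $B(I)$ is generated by the $B(I_0)$ with $I_0\Subset I$. We call this {\em inner continuity}; it holds in the same way for all covariant nets below. Since diffeomorphisms supported in $L$ move any $L_0\Subset L$ into any $K\subset L$, it follows that
\begin{equation}
B(L)=B(K)\vee\pi(A(L))\qquad(K\subset L). \tag{2.1}
\end{equation}

{\bf 2.2 Definition:} A {\em boundary CFT} is a representation $\pi$ of $A$, together with a local, isotonous, $U_\pi$-covariant net $B_+(O)\supset\pi(A(I))\vee\pi(A(J))$ over the double-cones within the strip. A {\em vacuum} for it is a M\"obius invariant vector which is cyclic and separating for each $B_+(O)$. The boundary CFT {\em induced} by a chiral extension $B$ is given by (1.1).

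{\bf 2.3 Definition:} A {\em bulk net} consists of commuting representations $\pi_+,\pi_-$ of $A$ on a Hilbert space $\HH$ and an irreducible isotonous net $B_2$ over the double-cones of the cylinder, such that
\[ \pi_+(A(I))\vee\pi_-(A(J))\subset B_2(O)\subset B_2(O')'. \]
We require covariance under $U_2(g_+,g_-):=U_{\pi_+}(g_+)U_{\pi_-}(g_-)$, and integer spin: $e^{2\pi i(L_0^+-L_0^-)}=1$ for the rotation generators $L_0^\pm$ of $\pi_\pm$.

The net is {\em split} if the $B_2(O)$ are factors and $B_2(O_1)\subset B_2(O_2)$ is split for $O_1\Subset O_2$. It is {\em complete} if it is split and, for all $m\geq1$ and $a_1<\dots<a_{2m}<a_{2m+1}=a_1+2\pi$,
\begin{equation}
\Big(\bigvee_{k\ \rm odd}B_2(a_k,a_{k+1})\Big)'=\bigvee_{k\ \rm even}B_2(a_k,a_{k+1}). \tag{2.2}
\end{equation}
It is {\em locally isomorphic} to a boundary CFT $B_+$ if there are isomorphisms $B_+(O)\to B_2(O)$ for all $O$ within the strip, compatible with inclusions, which take $\pi$ to $\pi_+$ on $A(I)$ and to $\pi_-$ on $A(J)$.

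By (A3), both generators $L_0^\pm$ of a bulk net are positive. By covariance, (2.2) extends to arbitrary spacelike separated double-cones with disjoint closures.

\section{Intertwiners of $\alpha$-induced endomorphisms}

Let $B$ be any chiral extension, and let $O=I\times J$ lie within the strip. A representation $\rho$ of $A$ on $H_0$ is {\em localized within} $I$ if it is the identity on $A(I_1')$ for some $I_1\Subset I$. By Haag duality it restricts to an endomorphism of $A(L)$.

We use the description of $\alpha$-induction by charge transporters (cf.\ \cite{CDR}), which needs no finiteness. Let $\rho$ be localized within $I$ or $J$. Choose $\hat L\Supset L$ and write $\rho=\Ad u\circ\tilde\rho$, with $\tilde\rho$ localized within $\hat L$ to the left of $L$. Then $u\in A(\hat L)$, and we put $\alpha^+_\rho=\Ad\pi(u)$ on $B(L)$. This extends $\rho$.

The restriction of $\alpha_\rho^+$ to $B(L_0)$, $L_0\subset L$, may be computed with any $\tilde\rho$ localized to the left of $L_0$, because two such transporters differ by an observable commuting with $B(L_0)$. Hence $\alpha^+_\rho$ is trivial on intervals to the right of the localization of $\rho$. It also maps $B(L_0)$ into $B(L)$ for $L_0\Subset L$, so it is an endomorphism of $B(L)$. Exchanging left and right defines $\alpha^-_\rho$. We write $\End(\alpha)=\alpha(B(L))'\cap B(L)$.

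{\bf 3.1 Theorem:} For every $O_0\Subset O$ there are $\sigma$ localized within $I$ and $\tau$ localized within $J$, independent of $B$, such that
\begin{equation}
B_+(O_0)\subset\End(\alpha^-_\sigma\alpha^+_\tau)\subset B_+(O). \tag{3.1}
\end{equation}
The second inclusion holds for all $\sigma,\tau$ so localized. Consequently
\[ B(K)'\cap B(L)=\bigvee_{\sigma,\tau}\End(\alpha^-_\sigma\alpha^+_\tau). \]

In the completely rational case one can decompose $\sigma,\tau$ into irreducibles and apply Frobenius reciprocity. This leads back to the charged intertwiners of \cite[Prop.~4.4]{LR04}. In general we need a sector whose range avoids a given interval. Its construction is a variant of the solitons of \cite{LX} and the annulus sector of \cite{BDH}.

{\bf 3.2 Lemma:} Let $I=(a,d)$ and $a<a'<b<c<d'<d$. There is a representation $\sigma$ on $H_0$ which is the identity on $A((a',d')')$ and satisfies $\sigma(A(I))\subset A((a,b))\vee A((c,d))$.

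{\it Proof:} For small $\delta>0$, let $W$ be a split unitary for $A((a-\delta,a'))$ and $A((d',d+\delta))$. If $s\in[a,a']$ and $s'\in[d',d]$, then $A((s,s'))$ commutes with $A((a-\delta,s))$ and $A((s',d+\delta))$. Therefore
\[ WA((s,s'))W^*\subset A((s,a-\delta+2\pi))\otimes A((d+\delta-2\pi,s')). \]
Choose $g_1\in G$ fixing $[a,a']$ pointwise with $g_1(a-\delta+2\pi)=b$, and $g_2\in G$ fixing $[d',d]$ pointwise with $g_2(d+\delta-2\pi)=c$. Compose $\Ad((U_0(g_1)\otimes U_0(g_2))W)$ with the natural isomorphism from $A((a,b))\otimes A((c,d))$ onto $A((a,b))\vee A((c,d))$. The result is a normal homomorphism $\sigma_0$ on $A(I)$. It is the identity on $A((a,a'))$ and $A((d',d))$, and
\[ \sigma_0(A((s,s')))\subset A((s,b))\vee A((c,s'))\subset A((s,s')). \]
We glue $\sigma_0$ to the identity representation of $A((a',d')')$ by Lemma A.1. Its hypothesis holds because two short intervals not contained in the same one of these two domains lie in $(s,s')$ and $(s,s')'$, for fixed interior points $s,s'$. \QED

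{\it Proof of the Theorem:} The endomorphism $\alpha=\alpha^-_\sigma\alpha^+_\tau$ is trivial on $B(K)$, which gives the second inclusion.

Let $O_0=I_0\times J_0$. Take $\sigma$ from Lemma 3.2 with $(b,c)=I_0$, and $\tau$ likewise for $J_0\Subset J$. The algebra $A(L)$ is generated by $A(I)$, $A(J)$ and algebras of short intervals on which $\sigma$ and $\tau$ are both trivial. So $\sigma\tau(A(L))$ lies in the algebra generated by intervals disjoint from $I_0\cup J_0$. Hence $\alpha(\pi(A(L)))$ commutes with $B_+(O_0)$, and so does $\alpha(B(K))=B(K)$. By (2.1), all of $\alpha(B(L))$ commutes with $B_+(O_0)$. This proves (3.1), and the last formula follows by inner continuity. \QED

\section{Removing the boundary}

The following theorem extends \cite[Thm.~4.1]{LR04} to arbitrary conformal nets and arbitrary index.

{\bf 4.1 Theorem:} Let $B$ be a split chiral extension of a conformal net $A$, and $B_+$ the induced net. There is a bulk net $B_2$ locally isomorphic to $B_+$. It is unique up to unitary equivalence, and it is complete. In particular, the inclusions
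\[ A(I)\vee A(J)\subset B(K)'\cap B(L)\qquad\hbox{and}\qquad A(I)\otimes A(J)\subset B_2(O) \]
are isomorphic.

In the completely rational case $B_2^\alpha$ is locally isomorphic to $B_+$ \cite{LR04,LR09}, so that $B_2=B_2^\alpha$ by uniqueness.

We first free $B_+$ from its position in the strip. We then represent it on the cylinder by joining $n$ copies of $H$ in a ring. Different values of $n$ yield the different cases of (2.2), and a comparison of these values yields integer spin.

\vskip2mm
{\bf 4.1. The local net without coordinates.}

In this subsection $O=I\times J$ may have sides of any finite length. A {\em chart} of $O$ is a pair $f=(f_+,f_-)$ of increasing smooth embeddings of $\bar I$ and $\bar J$ such that $fO$ lies within the strip.

For two charts $f,\tilde f$ there is $g\in G$ with $gf_\pm=\tilde f_\pm$. The isomorphism $\Ad U_\pi(g):B_+(fO)\to B_+(\tilde fO)$ does not depend on the choice of $g$. Indeed, two choices differ by a product of elements supported in $K_{fO}$ and in $L_{fO}'$, and these are implemented in $B(K_{fO})\vee B(L_{fO})'=B_+(fO)'$.

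The algebras $B_+(fO)$ are thus canonically identified with a single algebra $\MM(O)$. Restriction of charts gives inclusions $\MM(O_1)\subset\MM(O)$ for $O_1\subset O$. Every pair $f$ of increasing diffeomorphisms between the closed sides of $O$ and of $\tilde O$ gives, functorially, an isomorphism $\beta_f:\MM(O)\to\MM(\tilde O)$. The following properties are read off in any chart.

(M1) $\MM(O)\cong B(K)'\otimes B(L)$ is a factor. The algebras of spacelike separated subcones of $O$ commute.

(M2) If the sides of $O$ are shorter than $2\pi$, there are commuting embeddings $\iota_+:A(I)\to\MM(O)$ and $\iota_-:A(J)\to\MM(O)$, compatible with inclusions and with the action of $G\times G$. For $I_1\times J_1\subset O$, the algebra $\MM(I_1\times J_1)$ commutes with $\iota_+(A(E))$ if $E\subset I\setminus I_1$, and with $\iota_-(A(E))$ if $E\subset J\setminus J_1$. If $g_+,g_-$ are supported in $I,J$, then $\beta_{(g_+,g_-)}$ is implemented on $\MM(O)$ by $\iota_+(U_0(g_+))\,\iota_-(U_0(g_-))$.

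A {\em representation of $\MM$ on the cylinder} is a compatible family $\Phi$ of normal representations of the $\MM(O)$ with sides shorter than $2\pi$. We require that $\Phi\beta_z=\Phi$, so that $\pi_\pm=\Phi\iota_\pm$ are commuting representations of $A$, and that $\Ad U_2(g)\circ\Phi=\Phi\beta_g$ for $g\in G\times G$.

In such a representation the images of $\MM(O)$ and $\MM(O')$ commute. This follows from (M1) and inner continuity, since any $O_1\Subset O$ lies together with $O'$ in one double-cone.

\vskip2mm
{\bf 4.2. A ring of $n$ strips.}

Put $B_x=B((-x,x))$ for $0<x<\pi$, so that $B_+(a,b)=B_a'\cap B_b$. Put $P_s=B_{1+s}$ for $|s|\leq\frac14$. We write $\beta_k$ for the spatial translation by $k$. Let $\kappa:\MM(-\frac14,\frac14)\to B_+(\frac34,\frac54)$ be the isomorphism given by the chart $x\mapsto x+1$.

{\bf 4.2 Lemma:} There is a normal representation $\varphi$ of $\MM(-\frac14,\frac54)$ on $H\otimes H$ such that
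\begin{align}
&\varphi(m)=\kappa(m)\otimes1,\quad\varphi(\beta_1m)=1\otimes\kappa(m) &&(m\in\MM(-\tfrac14,\tfrac14)), \tag{4.1}\\
&\varphi(\MM(s,1+s'))=P_s'\otimes P_{s'} &&(|s|,|s'|\leq\tfrac14). \tag{4.2}
\end{align}

{\it Proof:} The chart $x\mapsto x+1$ identifies $\MM(s,1+s')$ with $(B_{1+s}\vee B_{2+s'}')'$. Let $W$ be a split unitary for $(B_{5/4},B_{7/4}')$. It carries this algebra onto $B_{1+s}'\otimes B_{2+s'}$. Choose an odd $g\in G$ with $g(x)=x-1$ on $[\frac74,\frac94]$, and put $\varphi=\Ad((1\otimes U_\pi(g))W)$. This gives (4.2). In the chart, $m$ lies in $B_{5/4}$ and $\beta_1m$ lies in $B_{7/4}'$, which gives (4.1). \QED

Fix $n\geq4$, and rescale the coordinates so that the cylinder has circumference $n$. On $\MM$ the rescaling acts through $\beta$. We call the tensor factors of $\HH_n=H^{\otimes n}$ {\em sites}, and label them by $\ZZ/n\ZZ$. For $k\in\ZZ$ let $O_k=O(k-\frac14,k+\frac54)$. Let $\varphi_k$ be the representation $\varphi\beta_{-k}$ of $\MM(O_k)$, acting on the sites $k$ and $k+1$. Then:

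(a) $\varphi_k$ and $\varphi_{k+1}$ agree on $\MM(O_k\cap O_{k+1})$, by (4.1). Also $\varphi_{k+n}\beta_n=\varphi_k$.

(b) Two time-zero double-cones, each contained in some $O_k$ and with bases disjoint modulo $n$, have commuting images.

To see (b), note that it is (M1) if they lie in the same $O_k$, and that it is trivial if they act on different sites. Otherwise they lie in $O_k$ and $O_{k+1}$, and a point $k+1+s$ with $|s|\leq\frac14$ separates their bases. By (4.2), they then act on the common site through $P_s$ and $P_s'$.

{\bf 4.3 Proposition:} There is a representation $\Phi_n$ of $\MM$ on the cylinder, acting on $\HH_n$, which agrees with $\varphi_k$ on all $O\Subset O_k$.

{\it Proof:} By (a), (b) and Lemma A.1, the maps $\varphi_k\iota_+$ extend to a representation $\pi_+$ of $A$, and the maps $\varphi_k\iota_-$ to a representation $\pi_-$. These commute. Indeed, for short $E,F$, the intervals $E$ and $-F$ either lie in the base of one $O_k$, where (M2) applies, or are disjoint, where (b) applies. So $U_2$ is defined.

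We apply Lemma A.2 to $\varphi_k$ and $U_2$. Condition (T1) holds by (M2). For (T2), let $g$ be the identity on $O=I\times J\Subset O_k$, so that $U_2(g)\in\pi_+(A(I'))\vee\pi_-(A(J'))$. Choose $O\subset O(a,b)\Subset O_k$. A short interval $E\subset I'$ either lies in the base of $O_k$ or is disjoint from $(a,b)$, modulo $n$. So $\pi_+(A(E))$ commutes with $\varphi_k(\MM(O))$ by (M2) or (b). The same holds for $\pi_-$, and (T2) follows by additivity.

We obtain a covariant family of representations for each $k$. Covariant families which agree on one double-cone agree on all. Hence (a) shows that these families coincide and are invariant under $\beta_z$. \QED

\vskip2mm
{\bf 4.3. Duality and uniqueness.}

Write $B_2(O)=\Phi_n(\MM(O))$ and $P=P_0$. By (4.2),
\begin{equation}
B_2(k,k+1)=P'\otimes P\quad\hbox{on the sites }k,\,k+1. \tag{4.3}
\end{equation}
For $0<l<n$, the algebras (4.3) with $0\leq k<l$ generate $P'\otimes\LL(H)^{\otimes(l-1)}\otimes P$ on the sites $0,\dots,l$, where $\LL(H)$ denotes all bounded operators. Those with $l\leq k<n$ generate its commutant. Locality therefore forces
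\begin{equation}
B_2(0,l)=\bigvee_{0\leq k<l}B_2(k,k+1)=B_2(l,n)'. \tag{4.4}
\end{equation}
By covariance, this is (2.2) for $m=1$. It also shows that $\Phi_n$ is irreducible.

If $n=2m$, then (4.3) gives (2.2) for $a_k=k$, by the commutation theorem for tensor products. Covariance gives it for all other positions. For $0<s<\frac14$ the inclusion
\[ B_2(s,1-s)=P_s'\otimes P_{-s}\subset P_{-s}'\otimes P_s=B_2(-s,1+s) \]
is split, and every pair $O_1\Subset O_2$ can be moved into this position.

{\bf 4.4 Proposition:} Every irreducible representation $\Psi$ of $\MM$ on the cylinder is unitarily equivalent to $\Phi_4$.

{\it Proof:} We follow \cite[Cor.~32]{KLM} and \cite[Cor.~2.15]{LR04}. Identify $\MM(O)$ with $B_2(O)$ on $\HH_4$, and let $D_1=O(0,1)$ and $D_2=O(2,3)$. On the factor $B_2(D_i')$, both $\Psi$ and the identity have properly infinite commutants. So $\Psi$ is equivalent to a representation $\Psi_i$ on $\HH_4$ which is the identity on $B_2(D_i')$.

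Let $u$ be a unitary with $u\Psi_1(\cdot)=\Psi_2(\cdot)u$. It commutes with $B_2(1,2)$ and $B_2(3,4)$, so $u\in B_2(D_1)\vee B_2(D_2)$. Let $D=O(-\frac12,\frac32)$. For $x\in B_2(D)$ we have $\Psi_2(x)=x$, and $\Psi_1(x)\in B_2(D)$ by Haag duality.

Now $B_2(D)\vee B_2(D_2)\cong B_2(D)\otimes B_2(D_2)$. Choose a normal functional $\phi$ such that $u_1=(\id\otimes\phi)(u)\in B_2(D_1)$ is non-zero. Then $u_1\Psi_1(x)=xu_1$ for $x\in B_2(D)$, and trivially also for $x\in B_2(D_1')$. The sides of $D$ and $D_1'$ cover the circle. So $u_1$ intertwines the representations $\pi_\pm$, hence $U_2$, hence $\Psi_1$ with $\Phi_4$. Both are irreducible, and the claim follows. \QED

In particular all $\Phi_n$ are equivalent, so $B_2$ satisfies (2.2) for every $m$. Since $\Phi_n\beta_z=\Phi_n$, the operator $e^{2\pi i(L_0^+-L_0^-)}$ is a scalar $\lambda$, and $\lambda$ does not depend on $n$.

\vskip2mm
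{\bf 4.4. Integer spin.}

{\bf 4.5 Proposition:} $\lambda=1$.

{\it Proof:} For $(g,Y)\in\tilde G$ put
\[ V_n(g)=U_{\pi_+}(g,Y)\,U_{\pi_-}(\bar g,\Theta Y\Theta)\quad\hbox{on }\HH_n. \]
The phase of $Y$ cancels, so by (A4) this is a true unitary representation of $G$. The rotation by $s$ is represented by $e^{is(L_0^+-L_0^-)}$.

If $g$ is supported in $(a,b)$, then $V_n(g)=\Phi_n(v(g))$ with $v(g)=\iota_+(Y)\iota_-(\Theta Y\Theta)\in\MM(a,b)$. For a diffeomorphism $f$ of space one has $\beta_{(f,\bar f)}(v(g))=v(fgf^{-1})$, with no phase. Thus $v(g)$ is unaffected by our rescalings.

Let $a<b<a+n$ be integers, in the rescaled coordinate. By (4.4), $\MM(a,b)$ is generated by the $\MM(k,k+1)$, on which $\Phi_n$ is given by $\varphi$. This has the following consequence.

$(*)$ If $g$ is supported in $(a,b)$, then $V_n(g)$ acts only on the sites $a,\dots,b$. The operator by which it acts does not depend on $n$, and it is unchanged when $g$ and the sites are translated together by an integer.

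Let $r$ be the translation by $1$, and $S_n$ the cyclic shift of the sites. Both $V_n(r)$ and $S_n$ conjugate $\varphi_k$ into $\varphi_{k+1}\beta_1$. By irreducibility,
\begin{equation}
V_n(r)=\mu_nS_n,\qquad\lambda=V_n(r)^n=\mu_n^n \tag{4.5}
\end{equation}
for some phase $\mu_n$.

Fix a diffeomorphism $g$ of $\RR$ which is the identity outside $(-3,3)$ and equals $r$ on $[-2,1]$. For $n\geq7$ let $g_n$ be its $n$-periodic version. Then $r=g_nh_n$, with $h_n$ supported in $(1,n-2)$. By $(*)$, $V_n(g_n)$ is a fixed operator $X$ on the sites $-3,\dots,3$, and $Z_n:=V_n(h_n)$ acts on the sites $1,\dots,n-2$.

Let $n=n_1+n_2$ with $n_1,n_2\geq7$, and regard $\HH_n=\HH_{n_1}\otimes\HH_{n_2}$ as two blocks of sites. Let $X_{ij}$ be $X$ acting on the last three sites of block $i$ followed by the first four sites of block $j$. On the long ring, $r$ is the product of $g_n$, the translate of $g_n$ by $n_1$, a copy of $h_{n_1}$ in the first block, and a copy of $h_{n_2}$ in the second. So $(*)$ gives
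\begin{align*}
V_n(r)&=X_{21}X_{12}\,(Z_{n_1}\otimes Z_{n_2}),\\
V_{n_1}(r)\otimes V_{n_2}(r)&=X_{11}X_{22}\,(Z_{n_1}\otimes Z_{n_2}).
\end{align*}
The operator $S_n(S_{n_1}\otimes S_{n_2})^*$ is the flip $F$ of the first sites of the two blocks. Hence
\[ X_{21}X_{12}X_{22}^*X_{11}^*=\frac{\mu_{n_1+n_2}}{\mu_{n_1}\mu_{n_2}}\,F. \]
Both operators act on fourteen sites, in a way that does not depend on $n_1,n_2$. So the ratio is a constant $\gamma$.

It follows that $\gamma\mu_{n_1+n_2}=(\gamma\mu_{n_1})(\gamma\mu_{n_2})$, so $\gamma\mu_n=\nu^n$ for some phase $\nu$ and all $n\geq7$. By (4.5),
\[ \lambda=\nu^{n^2}\gamma^{-n}\qquad(n\geq7). \]
Comparing $n$ with $n+1$ gives $\nu^{2n+1}=\gamma$ for all these $n$. Thus $\nu^2=1$ and $\gamma=\nu$, and $\lambda=\nu^{n(n-1)}=1$. \QED

{\it Proof of Thm.~4.1:} We have shown that $B_2$ is a complete bulk net. For $O$ within the strip, the identity chart identifies $\MM(O)$ with $B_+(O)$, so $\Phi_n$ is a local isomorphism.

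Let $\tilde B_2$ be another bulk net locally isomorphic to $B_+$. Apply Lemma A.2 to the local isomorphism on one double-cone within the strip. Condition (T1) holds by (M2), and (T2) holds by locality of $\tilde B_2$. Since $z$ is represented trivially, the result is an irreducible representation of $\MM$ on the cylinder, with local algebras $\tilde B_2(O)$. Prop.~4.4 gives the unitary equivalence. \QED

{\it Remark:} Prop.~4.5 applies to every irreducible representation of $\MM$ on the cylinder. For $B=A$ it is the property asked for in \cite[Problem~1.4]{G26}. We do not carry out the comparison of $\HH_n$ with the Connes fusion model used there.

\section{Varying the boundary conditions}

An {\em isomorphism} of chiral extensions is a compatible family of isomorphisms of the local algebras which respects the embeddings of $A$. It need not be unitarily implemented. Isomorphisms of boundary CFTs are defined in the same way.

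Two extensions $B^1,B^2$ are {\em Morita equivalent} if there is a chiral extension $B$ with $B\cong B^1$ and $B^c\cong(B^2)^c$. The Hilbert space of $B$ describes the strip with the first boundary condition on the left and the second on the right.

{\bf 5.1 Theorem:} For split chiral extensions $B^1,B^2$ of $A$, the following are equivalent.

(i) $B^1$ and $B^2$ are Morita equivalent.

(ii) The induced nets $B^1_+$ and $B^2_+$ are isomorphic.

(iii) The bulk nets of $B^1$ and $B^2$ are unitarily equivalent.

This generalizes \cite[Prop.~6.1]{LR04} and its converse in \cite{BKL}. We use the splitting theorem of Ge and Kadison \cite{GK}: if $R$ is a factor, every von Neumann algebra between $R\otimes1$ and $R\otimes S$ has the form $R\otimes S_0$.

{\it Proof:} (ii) and (iii) are equivalent by Thm.~4.1. The algebra $B_+(O)$ is the relative commutant of $B(K)$ in $B(L)$, and also that of $B^c(L')$ in $B^c(K')$. So (i) implies $B^1_+\cong B_+\cong B_+^2$.

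Assume (ii), identify the two induced nets, and write $M(a,b)$ for their time-zero algebras. As before, $B^i_x=B^i((-x,x))$. Fix $0<w<x_0<x_1<x_2<x_3<\pi$ and type I factors
\[ B^1_{x_0}\subset F_1\subset B^1_{x_1},\qquad B^2_{x_1}\subset F_2\subset B^2_{x_2},\qquad B^1_{x_2}\subset F_3\subset B^1_{x_3}. \]
Let $N_k=(B^i_w)'\cap F_k$, where $i=1,2,1$ for $k=1,2,3$. These are factors, and
\[ M(w,x_0)\subset N_1\subset M(w,x_1)\subset N_2\subset M(w,x_2)\subset N_3\subset M(w,x_3). \]
Because the $F_k$ are type I factors,
\[ (B^i_w)'=N_k\otimes F_k',\qquad M(w,x_3)=N_k\otimes(F_k'\cap B^i_{x_3}),\qquad N_3=N_1\otimes T, \]
where $T=F_1'\cap F_3$ is a type I factor. The splitting theorem gives $N_2=N_1\otimes T_1$ and $N_3=N_2\otimes T_2$. Hence $T\cong T_1\otimes T_2$, and $T_1$ is a type I factor.

Therefore both $(B^1_w)'=N_1\otimes F_1'$ and $(B^2_w)'=N_1\otimes T_1\otimes F_2'$ are tensor products of $N_1$ with an infinite type I factor. We obtain an isomorphism
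\[ \psi:(B^2_w)'\to(B^1_w)'\quad\hbox{which is the identity on }M(w,x_0). \]

Put $K_w=(-w,w)$ and $K_0=(-x_0,x_0)$, and let $K_w\Subset K\Subset K_0$. By the split property, $B^i(K)'$ is the relative commutant in $(B^i_w)'$ of the algebra $(B_w^i)'\cap B^i(K)\subset M(w,x_0)$. Hence
\begin{equation}
\psi(B^2(K)')=B^1(K)'. \tag{5.1}
\end{equation}
The representations $\pi^1$ of $A(K_0)$ and $\psi\pi^2$ of $A(K_w')$ agree on the two overlaps. By (5.1) they satisfy the commutation hypothesis of Lemma A.1. They therefore extend to a representation $\pi$ of $A$ on the Hilbert space of $B^1$.

We apply Lemma A.2 with $U_\pi$ twice: to the identity representation of $B^1(K_0)$, and to the representation $\psi$ of $(B^2)^c(K_w')$. Condition (T1) is clear in both cases.

For (T2) in the first case, let $R\Subset K_0$, and choose $K\supset R$ as in (5.1). Then $\pi(A(R'))$ is generated by $\psi\pi^2(A(K'))\subset B^1(K)'$ and by the $\pi^1(A(E))$ with $E\subset K_0\setminus R$. All of these commute with $B^1(R)$. The second case is symmetric, with $K$ chosen so that $R\subset K'$.

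We obtain chiral extensions $B\cong B^1$ and $C\cong(B^2)^c$ in the representation $\pi$. By (5.1), $C(K')=B(K)'$ for one $K$, and by covariance for all. So $C=B^c$. \QED

\section{Adding a boundary}

A {\em vacuum} of a bulk net is a vector $\Omega=T(\Omega_0\otimes\Omega_0)$ which is cyclic for each $B_2(O)$, where $T:H_0\otimes H_0\to\HH$ is an isometry intertwining the vacuum representation of $A\otimes A$ with $\pi_+\pi_-$. The following extends the existence theorem of \cite{CKL}, where $A$ is completely rational.

{\bf 6.1 Theorem:} Let $B_2$ be a split bulk net with a vacuum, over any conformal net $A$. Then $B_2$ is locally isomorphic to a boundary CFT $B_+$ which has a vacuum, and in which the M\"obius invariant vectors form a line. If $B_2$ is complete, then $B_+$ can be chosen to be the net induced by the chiral extension
\begin{equation}
B(L)=\bigvee_{L_O\subset L}B_+(O). \tag{6.1}
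\end{equation}

{\bf 6.2 Corollary:} Every two-dimensional local conformal net in the sense of \cite{KL}, with the split property and with equal left and right central charges $c>0$, is locally isomorphic to a boundary CFT on the half-plane in the sense of \cite[Def.~2.2]{LR04}, associated with the Virasoro net of central charge $c$.

We first construct a possibly reducible boundary CFT on the Hilbert space $\HH$ of $B_2$, and then decompose it.

\vskip2mm
{\bf 6.1. A reducible boundary.}

By (A2), for every double-cone $O=I\times J$ the product $\pi_+\pi_-$ extends to a normal representation $\pi_2^O$ of $A(I)\otimes A(J)$. Fix $O_*=I_*\times J_*=O(1,2)$ and a split unitary $W$ for $(A(I_*),A(J_*))$.

Let $E$ be an interval of length less than $\frac14$. Choose $O=I\times J\subset O_*$ such that $E$ is disjoint from $I\cup J$ in $S^1$. Then $WA(E)W^*\subset A(I')\otimes A(J')$, and we put
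\[ \pi_E=\pi_2^{O'}\circ\Ad W. \]
This does not depend on $O$. Indeed, it equals $\pi_+$ if $E\subset I_*$ and $\pi_-$ if $E\subset J_*$, and in all other cases there is a largest admissible $O$.

Any two such intervals admit a common $O$. So the $\pi_E$ are compatible, and they commute for disjoint intervals. By Lemma A.1 they extend to a representation $\pi$ of $A$ on $\HH$. It equals $\pi_+$ on $A(I_*)$ and $\pi_-$ on $A(J_*)$, and by additivity
\begin{equation}
\pi(A(K_O))\vee\pi(A(L_O'))\subset B_2(O')\qquad(O\subset O_*). \tag{6.2}
\end{equation}

Apply Lemma A.2 to the net $B_2$ on the strip, with $\beta_g=\Ad U_2(g,g)$, $U=U_\pi$, and the identity representation of $B_2(O_*)$. If $g=g_1g_2$ with $g_1,g_2$ supported in $I_*,J_*$, then $U_\pi(g)=U_2(g_1,g_2)$ up to a phase. This differs from $U_2(g,g)$ by an element of $B_2(O_*')$, so (T1) holds. Condition (T2) follows from (6.2) and locality.

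We obtain a covariant net $B_+$, locally isomorphic to $B_2$, with $B_+(O)=B_2(O)$ for $O\Subset O_*$. It is local, since two spacelike separated double-cones within the strip lie in a common one. By (6.2) and additivity, (6.1) defines a chiral extension, and $B_+(O)\subset B(K)'\cap B(L)$.

The isometry $TW$ intertwines the vacuum representation of $A$ with $\pi$. So $\Omega_+=TW\Omega_0$ is M\"obius invariant. By (A1), the closure of $B_+(O)\Omega_+$ contains $TWH_0$, which is $U_\pi$-invariant and contains $\Omega$. Write $O=gO_1$ with $O_1\Subset O_*$. That closure then contains $B_+(O)U_\pi(g)\Omega=U_\pi(g)B_2(O_1)\Omega$, which is dense. Thus $\Omega_+$ is cyclic for each $B_+(O)$, and by locality it is separating for each $B(L)$.

Let $N$ be the von Neumann algebra generated by all $B_+(O)$. It contains $\pi(A)$ and therefore $U_\pi$. Put $Z=\bigcap_LB(L)$, and let $e$ be the projection onto the M\"obius invariant vectors.

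{\bf 6.3 Lemma:} $Z=N'$ is abelian, and $e\HH=\overline{Z\Omega_+}$.

{\it Proof:} Since $Z\subset B(K_O)$, it commutes with every $B_+(O)$. So $Z\subset N\cap N'$, and $Z\Omega_+\subset e\HH$.

Let $x\in B(L)$, and let $\bar x\in B(L)$ be a weak limit point of its time averages under the dilations of $L$. A dilation invariant vector is M\"obius invariant, so $\bar x\Omega_+=ex\Omega_+$ by the mean ergodic theorem. For a M\"obius transformation $g$ near the identity, $\bar x$ and $\Ad U_\pi(g)(\bar x)$ lie in a common $B(\tilde L)$ and agree on $\Omega_+$. Hence they are equal. So $\bar x$ is M\"obius invariant and lies in $Z$. This proves $e\HH=\overline{Z\Omega_+}$.

In particular $Z$ is maximal abelian on $e\HH$. An element of $N'$ commutes with $e$ and with $Z$, so it agrees on $\Omega_+$ with an element of $Z$. As $\Omega_+$ is separating for $N'$, the two are equal. \QED

{\bf 6.4 Lemma:} If $B_2$ is complete, then $B(K)'\cap B(L)=B_+(O)\vee Z$.

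{\it Proof:} The inclusion $\supset$ is clear. By covariance we may take $O=O(a_3,a_4)$, where $1<a_1<\dots<a_6<2$. Let $b\in B(K)'\cap B(L)$. It commutes with $B_2(a_1,a_3)$ and $B_2(a_4,a_6)$. So by (2.2),
\[ b\in B_2(O)\vee B_2(O(a_1,a_6)')\subset B_2(O)\vee Q\cong B_2(O)\otimes Q, \]
where $Q=B_2(O(a_2,a_5)')$. By (6.2), $Q$ contains $\pi(A((-a_2,a_2)))$ and $\pi(A((-a_5,a_5)'))$, and $b$ commutes with both.

Every slice $(\phi\otimes\id)(b)$ therefore commutes with these two algebras. The slice lies in $B_2(O(a_1,a_6)')$, so it also commutes with $B_2(a_1,a_6)$. The latter contains $B_+(O)$, $\pi(A((a_1,a_6)))$ and $\pi(A((-a_6,-a_1)))$. The four intervals cover the circle. Hence the slice commutes with $U_\pi$ and $B_+(O)$, and so lies in $N'=Z$. The slice map theorem gives $b\in B_2(O)\otimes(Z\cap Q)$. \QED

\vskip2mm
{\bf 6.2. Decomposition.}

{\it Proof of Thm.~6.1:} Decompose $\HH=\int^\oplus H^\xi\,d\xi$ and $\Omega_+=\int^\oplus\Omega^\xi\,d\xi$ over $Z$. We use standard reduction theory \cite[Sect.~IV.8]{T}; compare \cite[App.~C]{KLM}.

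Each $B_+(O)$ and each $\pi(A(E))$ lies in a type I factor commuting with $Z$. Its identity representation is therefore a direct integral of {\em normal} representations. Fix these for the countably many $O$ and $E$ with endpoints in $\pi{\mathbb Q}$. Outside a null set they are mutually compatible, as one checks on countable $\sigma$-weakly dense subsets. By restriction they define representations $\pi^\xi$ of $A$ and $\Phi^\xi$ of $B_+$. The latter are faithful on each local algebra, because these are factors.

Each $U_\pi(g,Y)$ is a product of local operators, so it decomposes into the $U_{\pi^\xi}(g,Y)$. Outside a further null set, $\Phi^\xi$ is covariant for a countable dense set of $g$, hence for all $g$ by continuity and normality. Thus $B_+^\xi(O)=\Phi^\xi(B_+(O))$ is a boundary CFT locally isomorphic to $B_2$.

For almost all $\xi$, the vector $\Omega^\xi$ is M\"obius invariant and cyclic for every $B^\xi_+(O)$, hence also separating. The projection $e$ decomposes into the projections onto the invariant vectors of the fibres. By Lemma 6.3, almost all of these have rank one.

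Finally, $B_+(O)\vee Z$ decomposes into the $B^\xi_+(O)$, and $B(L)$ into the algebras $B^\xi(L)$ defined by (6.1). If $B_2$ is complete, Lemma 6.4 gives $B^\xi(K)'\cap B^\xi(L)=B^\xi_+(O)$ for one $O$ and almost all $\xi$. Covariance gives it for all $O$. Any $\xi$ outside the exceptional sets proves the theorem. \QED

{\it Proof of Cor.~6.2:} The net extends to the cylinder and contains the tensor product of its two Virasoro nets \cite{KL}. It is thus a split bulk net with a vacuum over the Virasoro net. Restrict the boundary CFT of Thm.~6.1 to the half-plane.

Of the conditions in \cite[Def.~2.2]{LR04}, only joint irreducibility remains to be checked. The algebra generated by one $B_+(O)$ and the chiral observables of the half-plane contains all local algebras of the half-plane, by covariance under localized diffeomorphisms. These act irreducibly by \cite[Prop.~3.3]{LR04}, applied to the time translations, whose invariant vectors are M\"obius invariant. \QED

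\section{Conclusion}

The passage from a chiral extension to a two-dimensional theory does not depend on rationality. The induced algebras are always generated by $\alpha$-induction intertwiners (Sect.~3). A split extension has a unique bulk net, which is complete and has integer spin (Sect.~4), and which remembers exactly the Morita class of the extension (Sect.~5). A split bulk net over $A$ with a vacuum always has a boundary (Sect.~6).

We have not shown that the extension obtained in Thm.~6.1 is split, or that its conformal Hamiltonian has discrete spectrum. In particular, Cor.~6.2 does not assert the existence of a boundary state of finite entropy. We also leave open whether every complete bulk net comes from a split extension. A positive answer would turn Thm.~5.1 into a bijection between Morita classes and complete bulk nets.

\appendix
\section{Gluing and transport}

The first lemma is a version of the gluing lemma for sectors in \cite{BDH}. We include a proof which does not use strong additivity.

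{\bf A.1 Lemma:} Suppose that normal representations $\pi_E$ of $A(E)$ on one Hilbert space are given for the intervals $E$ of an open cover of $S^1$, and that they agree on common subintervals. If the images of disjoint short intervals commute, then the $\pi_E$ extend to a unique representation of $A$.

{\it Proof:} The map $\pi_F$ is defined by restriction for every short $F$. Let $g$ be supported in $E_0\Subset E$, with $E$ in the cover, and put $V=\pi_E(U_0(g))$. For short $F$,
\[ \Ad V\circ\pi_F=\pi_{gF}\circ\Ad U_0(g). \]
This is clear if $F\subset E$. Otherwise $F$ is disjoint from $E_0$, and both sides equal $\pi_F$ by the hypothesis and additivity. Such elements generate $G$, so a unitary $V$ with this property exists for every $g\in G$.

Given an interval $I$, choose $g$ with $gI\subset E$, and put $\pi_I=\Ad V^*\circ\pi_E\circ\Ad U_0(g)$. This is normal and agrees with $\pi_F$ for all short $F\subset I$. By additivity, the $\pi_I$ are unique and compatible, and they extend the given representations. \QED

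The second lemma is used in three situations: $\Gamma=G$ acting on intervals, $\Gamma=G$ acting on double-cones within the strip, and $\Gamma=G\times G$ acting on double-cones with sides shorter than $2\pi$. We call these sets {\em regions}. ``Supported in $I\times J$'' means supported in $I\cup J$ in the second situation, and is understood componentwise in the third.

{\bf A.2 Lemma:} Let $N$ be a net of von Neumann algebras over the regions, with a compatible action $\beta$ of $\Gamma$. Let $\varphi$ be a normal representation of $N(R_0)$, and $U$ a projective unitary representation of $\Gamma$ on the same space. Assume for all $R\Subset R_0$:

(T1) If $g$ is supported in $R_0$, then $\Ad U(g)\circ\varphi=\varphi\beta_g$ on $N(R)$.

(T2) If $g$ is the identity on $R$, then $\beta_g$ is trivial on $N(R)$, and $U(g)$ commutes with $\varphi(N(R))$.

Then there is a unique compatible family $\Phi$ of normal representations of all $N(R)$ which agrees with $\varphi$ for $R\Subset R_0$ and satisfies $\Ad U(g)\circ\Phi=\Phi\beta_g$ for all $g\in\Gamma$.

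{\it Proof:} If $R\Subset R_0$ and $gR\Subset R_0$, write $g=hk$, with $h$ supported in $R_0$ and $k$ the identity on $R$. By (T1) and (T2), $\Ad U(g)\circ\varphi=\varphi\beta_g$ on $N(R)$. Hence the formula
\[ \Phi=\Ad U(g)\circ\varphi\circ\beta_g^{-1}\quad\hbox{on }N(gR)\qquad(g\in\Gamma,\ R\Subset R_0) \]
is unambiguous. It defines $\Phi$ on all regions, by transitivity. The family is compatible, because two nested regions can be moved into $R_0$ together. \QED

\end{document}
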